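\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand\RR{{\mathbb R}}
\newcommand\cT{{\mathcal T}}

\title{Shortest paths and path comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of the all-pairs shortest path problem for algorithms which access the weights only by comparing paths. Consider a digraph with $n$ nodes and $m$ arcs of non-negative real weight, of which $m^*$ lie on shortest paths. We give a deterministic algorithm which runs in time $O(n^2+nm^*+m\log n)$, and thus in time $O(nm)$ for $m\ge n$. This matches the lower bound of Karger, Koller and Phillips (1993). The algorithm runs Dijkstra's method from all sources at once, with a stack in place of each priority queue. We further show that $O(n^2+nm^*)$ path comparisons suffice for every digraph, however dense. This answers a recent question.
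\end{abstract}

\section{Introduction}
\noindent
Finding the shortest paths between all pairs of nodes of a weighted digraph is one of the oldest problems in combinatorial optimization. For $n$ nodes and $m$ arcs of non-negative real weight, Dijkstra's algorithm \cite{Dijkstra} with Fibonacci heaps \cite{FT} takes time $O(nm+n^2\log n)$. Karger, Koller and Phillips \cite{KKP} observed that this algorithm, like most of the classical ones, is \emph{path-comparison based}: it learns about the weights only by asking which of two paths is lighter. They proved that such algorithms need $\Omega(nm)$ comparisons in the worst case. They also obtained the upper bound $O(nm^*+n^2\log n)$, where $m^*$ counts the \emph{essential} arcs, i.e., those which lie on shortest paths; see also McGeoch \cite{McGeoch}. For sparse digraphs a logarithmic factor has separated the two bounds since.

Progress has come from stronger models of computation. Using arbitrary additions and comparisons of weights, Pettie achieved the time bound $O(nm+n^2\log\log n)$ \cite{Pettie04}, which is the best published one we know for real weights on digraphs with $O(n)$ arcs. He also showed that $O(nm\log\alpha(m,n))$ such operations suffice if all other work is free \cite{Pettie02}. Orlin and V\'egh reached time $O(nm)$ for integer weights on a word RAM \cite{OV}. The path-comparison model was taken up again in the recent preprint \cite{Ess}. Its main open question is whether deterministic time $O(n^2+nm^*+m)$ is possible in that model. It also asks whether some family of dense digraphs with $m^*=O(n)$ requires $\omega(n^2)$ path comparisons \cite[\S12]{Ess}.

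Our first contribution closes the gap left in \cite{KKP}. We give a deterministic path-comparison based algorithm with running time $O(n^2+nm^*+m\log n)$ (Theorem~\ref{thm:time}). Hence the complexity of the problem in this model is $\Theta(nm)$ for all $m\ge n$ (Corollary~\ref{cor:optimal}). This also removes the term $n^2\log\log n$ from Pettie's bound. Our second contribution is that $O(n^2+nm^*)$ path comparisons always suffice (Theorem~\ref{thm:comparisons}), so the answer to the second question of \cite{Ess} is negative. The latter result counts comparisons only. As for running time, we answer the main question of \cite{Ess} affirmatively whenever $m=O(n^2/\log n)$, but not for the densest digraphs.

Like Brodnik and Grgurovi\v{c} \cite{BG}, we determine the $k$th nearest node for all sources simultaneously. Usually a source can read off its next node from what one of its neighbors has already found. The exception occurs when both have reached the same set of nodes, and this is why each round in \cite{BG} calls a single-source algorithm. We replace these calls by an exchange of guesses. A source may revise its guess many times within a round. Yet it keeps the superseded guesses on a stack, and so it never makes the same guess twice.

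Section~\ref{sec:lockstep} fixes the model and then describes and analyzes this algorithm. Section~\ref{sec:dense} deals with dense digraphs, where we cannot afford to sort the arcs. There we first count the combinatorial types of weight functions with few essential arcs by means of hyperplane arrangements. Then we let these types vote on the outcome of comparisons. Two problems which remain open are stated at the end.

\section{Shortest paths in lockstep}\label{sec:lockstep}
\subsection{The setting}
Let $\Gamma$ be a digraph on the node set $[n]$ with $m$ arcs, without loops or parallel arcs, and let $w$ assign a non-negative real weight to each arc. We assume $n\ge4$, and $\log$ is the binary logarithm. A \emph{path} is a directed walk without repeated nodes. An algorithm knows $\Gamma$, but its only access to $w$ is the \emph{path comparison}, which reports the sign of $w(P)-w(Q)$ for two paths $P$ and $Q$. Time is measured on a random access machine with words of $O(\log n)$ bits, where a path comparison is one step.

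Ties have to be broken consistently. With a walk $P=(v_0,\dots,v_\ell)$ we associate the sequence
\[
(w(P),\,\ell,\,v_\ell,\,v_{\ell-1},\,\dots,\,v_0)\enspace,
\]
and we let $\prec$ be the total order on all walks given by comparing these sequences lexicographically. For two paths a single path comparison decides the order. Writing concatenation as a product, we have the following two properties.
\begin{enumerate}[label=(O\arabic*)]
\item If $P\prec Q$, then $RP\prec RQ$ and $PR\prec QR$, whenever both sides are defined.
\item Each proper subwalk of a walk $P$ is smaller than $P$.
\end{enumerate}
It follows that deleting a closed subwalk makes a walk smaller. So, if $t$ is reachable from $s$, there is a least walk from $s$ to $t$, and it is a shortest path. This is the \emph{canonical path} $P(s,t)$. By (O1) all subpaths of canonical paths are canonical. An arc is \emph{essential} if it is a canonical path, or equivalently, if it lies on some shortest path. We write $m^*$ for the number of essential arcs. The task is to find the last arc of every non-trivial canonical path.

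\begin{remark}
If all weights are positive we may replace the entry $\ell$ by $-\ell$ in the sequence above. Then (O1), (O2) and all our proofs remain valid. In this case $m^*$ counts only those arcs which are the unique shortest path between their ends, as in \cite{McGeoch}.
\end{remark}

\subsection{Balls and exits}
For a node $s$ let $L(s)$ be the list of the nodes $t$ reachable from $s$, sorted by increasing $P(s,t)$. It begins with $s$. The \emph{ball} $B_k(s)$ is the set of the first $k$ nodes of $L(s)$, or of all of them if there are fewer.

Now fix $k\ge1$. An \emph{exit} of $s$ is an arc $e=(x,t)$ with $x\in B_k(s)$ and $t\notin B_k(s)$. Its \emph{key} at $s$ is the walk $P(s,x)\,e$. This is a path, as all nodes of $P(s,x)$ lie in $B_k(s)$. Notice that the key does not depend on $k$, and that distinct exits have distinct keys.

If $L(s)$ has at most $k$ entries, then $s$ has no exit. Otherwise let $t$ be entry number $k+1$, the \emph{next node} of $s$. The last arc of $P(s,t)$ is an exit with key $P(s,t)$, and we denote it by $\varepsilon(s)$. The key of any exit $(x',t')$ is at least $P(s,t')\succeq P(s,t)$. Thus $\varepsilon(s)$ is the exit with the least key, which is the principle behind Dijkstra's algorithm. The following is a form of the observation on which \cite{BG} is based.

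\begin{lemma}\label{lem:inherit}
Let $t$ be the next node of $s$. Suppose that $P(s,t)$ has at least two arcs, and let $(s,u)$ be the first one. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The node $t$ lies in $B_k(u)$, it is the first node of $L(u)$ outside $B_k(s)$, and $\varepsilon(s)$ is the last arc of $P(u,t)$.
\item We have $B_k(u)=B_k(s)$, the next node of $u$ is $t$, and $\varepsilon(u)=\varepsilon(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $P(s,t)=(s,u)\,P(u,t)$, so $P(u,t)$ ends with $\varepsilon(s)$. If $y$ precedes $t$ in $L(u)$, then (O1) yields
\[
P(s,y)\ \preceq\ (s,u)\,P(u,y)\ \prec\ (s,u)\,P(u,t)\ =\ P(s,t)\enspace,
\]
and hence $y\in B_k(s)$. In particular, at most $k$ nodes precede $t$ in $L(u)$. If there are fewer than $k$ we obtain (a), and if there are exactly $k$ we obtain (b).
\end{proof}

\subsection{The algorithm}
We first sort the arcs leaving each node by $\prec$. Then we proceed in rounds $k=1,\dots,n-1$. At the start of round $k$ we know the first $k$ entries of each list $L(s)$ along with their canonical paths. The purpose of the round is to find $\varepsilon(s)$ for all $s$.

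Each node $s$ owns a stack of arcs, which is empty at the very beginning and is kept from one round to the next. Moreover, for all nodes $u$ and $x$ we maintain the set
\[
C(u,x)\ =\ \{\,s\ne x \mid x\in B_k(s)\text{ and the second node of $P(s,x)$ is $u$}\,\}\enspace.
\]
These are the known children of $u$ in the tree of canonical paths which end in $x$. Similar lists of extensions occur in the work of Demetrescu and Italiano \cite{DI}.

There is one basic operation, and it is recursive. To \emph{offer} an arc $e=(x,t)$ to a node $s$ means the following.
\begin{quote}
If $e$ is an exit of $s$, and if the stack of $s$ is empty or its top arc has a larger key at $s$ than $e$, then push $e$ onto this stack and offer $e$ to each node in $C(s,x)$. Otherwise do nothing.
\end{quote}
The \emph{direct exit} of $s$ is the least arc $(s,t)$ with $t\notin B_k(s)$, if there is one. Its key is the arc itself. We call $s$ \emph{urgent} if it has a direct exit which would be pushed if it were offered to $s$. Round $k$ consists of four steps.
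\begin{enumerate}[label=(\arabic*)]
\item For each $s$, pop arcs from the stack of $s$ as long as the head of the top arc lies in $B_k(s)$.
\item Consider each essential arc $(s,u)$ with $u\in B_k(s)$. If $B_k(u)\not\subseteq B_k(s)$, let $t$ be the first node of $L(u)$ outside $B_k(s)$, and offer the last arc of $P(u,t)$ to $s$. Otherwise offer the top arc of the stack of $u$, if any, to $s$.
\item While there are urgent nodes, choose the one whose direct exit is least, and offer this arc to it.
\item For each $s$ with a non-empty stack, let $e=(x,t)$ be the top arc. Append $t$ to the list of $s$, and record $P(s,t)=P(s,x)\,e$.
\end{enumerate}
The arcs in Step~2 are known at that time: they are the recorded canonical paths with one arc.

\begin{example}
Consider the digraph on four nodes with the weighted adjacency matrix
\[
\begin{pmatrix}
\infty&2&14&16\\
2&\infty&10&\infty\\
\infty&\infty&\infty&7\\
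\infty&\infty&\infty&\infty
\end{pmatrix}\enspace.
\]
In round $2$ the nodes $1$ and $2$ share the ball $\{1,2\}$, and Step~2 leaves both stacks empty. Both nodes are urgent. Step~3 pushes $(2,3)$ at node $2$ and passes it on to node $1$, where its key has weight $12$. Now node $1$ is no longer urgent, and the non-essential arc $(1,3)$ is never pushed.

In round $3$, Step~2 pushes $(3,4)$ at the nodes $2$ and $1$, with keys of weight $17$ and $19$. Then Step~3 pushes $(1,4)$ at node $1$, on top of $(3,4)$. This arc is passed on to node $2$, which declines it, since there its key has weight $18$.
\end{example}

\subsection{Correctness and running time}
For the next two lemmas we consider round $k$ and assume that the earlier rounds have worked correctly.

\begin{lemma}\label{lem:stack}
Up to the end of this round no arc is pushed twice onto the same stack. Once $\varepsilon(s)$ has been offered to $s$, it is the top arc of the stack of $s$ for the rest of the round.
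\end{lemma}
\begin{proof}
Keys never change, and so the keys on each stack strictly decrease from bottom to top. Hence an arc is not pushed again while it is on the stack. After it has been popped its head lies in the ball, and it is never an exit again.

Throughout Steps~2 and~3 the top arc of a non-empty stack is an exit, and nothing is popped. The second claim follows since $\varepsilon(s)$ is the exit with the least key.
\end{proof}

\begin{lemma}\label{lem:urgent}
Consider any moment at which Step~3 looks for urgent nodes. Suppose that $\varepsilon(s)=(x,t)$ exists but is not the top arc of the stack of $s$. Then $x$ is urgent, and $\varepsilon(s)$ is the direct exit of $x$.
\end{lemma}
\begin{proof}
Write $e=\varepsilon(s)$. We use induction on the number of arcs of $P(s,t)$. If there is only one, then $x=s$. As $e$ has the least key of all exits, it is the direct exit, and $s$ is urgent.

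Otherwise let $(s,u)$ be the first arc of $P(s,t)$. It is essential and $u\in B_k(s)$, so it was considered in Step~2. By Lemma~\ref{lem:stack} the arc $e$ has not been offered to $s$ in this round. This excludes case (a) of Lemma~\ref{lem:inherit}. We conclude that $B_k(u)=B_k(s)$ and $e=\varepsilon(u)$.

Assume that $e$ is the top arc of the stack of $u$. If it was pushed there in this round, then it was offered to all nodes in $C(u,x)$. This set contains $s$, because $P(s,x)$ is a non-trivial initial part of $P(s,t)$. If it was pushed in an earlier round, then it has been on top since the end of Step~1, and Step~2 offered it to $s$. Both alternatives are impossible. So $e$ is not the top arc at $u$, and the induction hypothesis applies to $u$.
\end{proof}

\begin{proposition}\label{prop:correct}
The algorithm finds all lists $L(s)$ and all canonical paths. Only essential arcs are ever offered.
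\end{proposition}
\begin{proof}
We argue by induction on the rounds. Each iteration of Step~3 causes a push, so by Lemma~\ref{lem:stack} this step terminates. At its end no node is urgent. By Lemma~\ref{lem:urgent} the top arc at $s$ then equals $\varepsilon(s)$ whenever the latter exists. If it does not exist, then $s$ has no exit and its stack is empty. Hence Step~4 is correct.

Step~2 and the recursive offers only use arcs of canonical paths and arcs which are on some stack already. So it remains to examine the direct exit $f$ of the node $s$ chosen in Step~3. Since $s$ is urgent, $\varepsilon(s)=(x,t)$ is not on top of its stack. By Lemma~\ref{lem:urgent} the arc $\varepsilon(s)$ is the direct exit of an urgent node. The choice of $s$, property (O2) and the minimality of the key $P(s,t)$ give
\[
f\ \preceq\ \varepsilon(s)\ \preceq\ P(s,t)\ \preceq\ f\enspace.
\]
Thus $f$ is a canonical path.
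\end{proof}

\begin{theorem}\label{thm:time}
All shortest paths in a digraph with non-negative weights can be found by a deterministic path-comparison based algorithm in time $O(n^2+nm^*+m\log n)$.
\end{theorem}
\begin{proof}
The initial sorting takes time $O(m\log n)$. In an $n{\times}n$-table we store, for each $t\in B_k(s)$, the last arc, the second node and the number of arcs of $P(s,t)$. A new entry is obtained in constant time from the entry of $(s,x)$ in Step~4, and it adds $s$ to a single set $C(u,t)$. The table decides membership in balls. Two keys are compared in constant time, as they differ in their last two nodes.

For each arc $(s,u)$ in Step~2 we keep a pointer which marks the longest known initial part of $L(u)$ contained in $B_k(s)$. Since balls grow, it only moves forward. Likewise, the direct exit of $s$ is found by a pointer which moves forward through the sorted arcs leaving $s$. All these pointers together move $O(nm^*+m)$ times.

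Step~2 starts at most $m^*$ offers per round. Each iteration of Step~3 pushes an essential arc onto the stack of its own tail. By Lemma~\ref{lem:stack} there are at most $m^*$ iterations in all rounds together. Hence we look for the least urgent node at most $m^*+n$ times, and each time we simply scan all $n$ nodes.

It remains to count the recursive offers. Fix an essential arc $e=(x,t)$ and a node $s$. The arc $e$ is offered to $s$ recursively only when it is pushed at the second node of $P(s,x)$. By Lemma~\ref{lem:stack} this happens at most once. So there are at most $nm^*$ recursive offers. There are also at most $nm^*$ pushes and pops, and the remaining work is $O(n)$ per round.
\end{proof}

Karger, Koller and Phillips \cite{KKP} constructed, for $n\le m\le n^2$, digraphs with $O(n)$ nodes and $O(m)$ arcs on which $\Omega(nm)$ path comparisons are necessary. Since $m^*\le m$ and $\log n\le n$, we arrive at the following.

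\begin{corollary}\label{cor:optimal}
For $m\ge n$ the worst-case complexity of the all-pairs shortest path problem in the path-comparison model is $\Theta(nm)$. This holds for the running time as well as for the number of comparisons.
\end{corollary}

\begin{remark}
If we store the weight of each recorded path, every path comparison above takes at most two additions and one comparison of real numbers. Thus the bound $O(nm)$ also holds in the model of \cite{Pettie04}. With subtraction it extends to arbitrary real weights without negative cycles, as Johnson's reweighting by a potential takes time $O(nm)$ \cite{Johnson}.
\end{remark}

\section{Dense digraphs}\label{sec:dense}
Our next goal is to get rid of the term $m\log n$. From now on we count path comparisons only, and all other computation is free. The difficulty is that the few essential arcs are hidden among up to $n^2$ others, each of which may be only slightly heavier than the shortest path between its ends.

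\subsection{Types of weight functions}
The \emph{type} of a weight function on $\Gamma$ consists of all its canonical paths together with the order $\prec$ on all walks of the form $P(s,u)\,P(u,t)$. As trivial paths are allowed, this includes the order of the canonical paths themselves. Let $\kappa=\lceil n\log n\rceil$, and let $\cT$ be the set of types of those weight functions on $\Gamma$ which have at most $\kappa$ essential arcs. This set depends on $\Gamma$ only. The next lemma follows by repeated squaring, as in Gusfield's bound for parametric shortest paths \cite{Gusfield} and its version for several parameters \cite{BFP}.

\begin{lemma}\label{lem:types}
We have $|\cT|\le 2^{O(n\log^3 n)}$.
\end{lemma}
\begin{proof}
Any $N$ linear forms on $\RR^d$ attain at most $(2N+1)^d$ sign vectors. Indeed, the maximal number $g(N,d)$ satisfies $g(N,d)\le g(N-1,d)+2g(N-1,d-1)$, with $g(0,d)=g(N,0)=1$.

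There are at most $n^{2\kappa}$ choices for the set $H$ of essential arcs. We fix one of them and regard the weights on $H$ as a point in a space of dimension at most $\kappa$. Let $P_i(s,t)$ be the least walk from $s$ to $t$ in $H$ with at most $2^i$ arcs, if it exists. The family $P_0$ is determined by $H$. Given the family $P_i$, there are at most $n^3$ walks $P_i(s,u)\,P_i(u,t)$. Their order is determined by the signs of at most $n^6$ linear forms, so it can be chosen in at most $(2n^6+1)^\kappa$ ways. This order determines $P_{i+1}$, because by (O1) the walk $P_{i+1}(s,t)$ is the least of these walks from $s$ to $t$.

Canonical paths use essential arcs only. Hence $P_i$ is the family of canonical paths for $i=\lceil\log n\rceil$, and one further step determines the type. Altogether we obtain
\[
|\cT|\ \le\ n^{2\kappa}\,(2n^6+1)^{\kappa(\lceil\log n\rceil+1)}\enspace.\qedhere
\]
\end{proof}

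Until the proof of Theorem~\ref{thm:comparisons} we assume $m^*\le\kappa$, so that the true type lies in $\cT$.

\subsection{Pivots and buckets}
For an arc $e=(s,t)$ we abbreviate $P(e)=P(s,t)$; clearly $P(e)\preceq e$. A \emph{presorting} consists of arcs $q_1\prec\dots\prec q_p$, called \emph{pivots}, and a division of all arcs of $\Gamma$ into two classes. We add formal symbols $q_0$ and $q_{p+1}$ which are smaller and larger, respectively, than all walks.
\begin{enumerate}[label=(\roman*)]
\item A \emph{located} arc $e$ comes with the index $j\in\{0,\dots,p\}$ for which $q_j\preceq e\prec q_{j+1}$. The located arcs with index $j$ form the $j$th \emph{bucket}.
\item A \emph{deferred} arc $e$ comes with a pivot $q\preceq e$, its \emph{deadline}. It is \emph{late} if $q\preceq P(e)$.
\end{enumerate}
If we list the canonical paths in increasing order, then a deferred arc is superseded before its deadline is reached, unless it is late. We do not need to know in advance which arcs are late.

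\begin{proposition}\label{prop:presort}
With $O(n^2)$ comparisons of arcs one can find a presorting which has $O(n^{3/2})$ pivots, buckets of size $O(\sqrt n)$ and $O(n^2/\log n)$ late arcs.
\end{proposition}
\begin{proof}
We use multiplicative weights in the manner of Littlestone and Warmuth \cite{LW}. Let $\beta=\lceil\sqrt n\rceil$ and $\delta=1/\log n$. We start without pivots and with one empty bucket, and we treat the arcs one after another.

A \emph{scenario} is a type in $\cT$ together with an integer $r(q)\in\{0,\dots,n^2\}$ for each current pivot $q$. It \emph{claims} $q\preceq P(e)$ if, in this type, the path $P(e)$ is not among the $r(q)$ least canonical paths. By convention every scenario claims $q_0\preceq P(e)$, and none claims $q_{p+1}\preceq P(e)$. The \emph{true scenario} has the true type, and its $r(q)$ is the number of canonical paths smaller than $q$. It claims exactly those relations which hold. Each scenario carries a mass, which initially is $1/|\cT|$.

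To treat the arc $e$, let $j$ be the largest index such that the scenarios which claim $q_j\preceq P(e)$ carry at least a fraction $\delta$ of the current total mass. We compare $e$ with $q_j$ and $q_{j+1}$.
\begin{itemize}
\item If $e\prec q_j$, we call this a \emph{failure}. We delete all scenarios which claim $q_j\preceq P(e)$, and we treat $e$ anew.
\item If $q_j\preceq e\prec q_{j+1}$, we put $e$ into the $j$th bucket.
\item If $q_{j+1}\preceq e$, we defer $e$ with deadline $q_{j+1}$. We double the mass of each scenario which claims $q_{j+1}\preceq P(e)$.
\end{itemize}
Whenever a bucket reaches the size $2\beta$, its $(\beta+1)$st smallest arc becomes a new pivot $q$. This splits it into two buckets of size $\beta$ and takes $O(\beta)$ comparisons \cite{BFPRT}. Each scenario is then replaced by its $n^2+1$ extensions by a value $r(q)$, which share its mass equally. At most $m/\beta$ pivots arise, and all splits together take $O(m)$ comparisons.

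Suppose that $F$ failures have occurred so far and that $\lambda$ late arcs have been deferred. A failure multiplies the total mass by at most $1-\delta$. By the maximality of $j$, deferring an arc multiplies it by at most $1+\delta$. The true scenario is never deleted, since $e\prec q_j$ implies $P(e)\prec q_j$. Its mass is doubled once for each late arc. With
\[
b\ =\ \log|\cT|+\frac m\beta\log(n^2+1)\ =\ O(n^{3/2}\log n)
\]
we therefore get
\[
2^{\lambda-b}\ \le\ (1+\delta)^m(1-\delta)^F\ \le\ \exp\bigl(\delta(m-F)\bigr)\enspace.
\]
This yields $F\le m+b\log n=O(n^2)$ and $\lambda\le b+2m/\log n=O(n^2/\log n)$. In particular, the procedure terminates. Apart from the splits it makes at most $2(m+F)$ comparisons.
\end{proof}

\subsection{The sweep}
We now list all canonical paths in increasing order, as in the Hidden Paths Algorithm of \cite{KKP}. At any time an initial part of this list is \emph{known}, and at the beginning this part consists of the trivial paths. A walk from $s$ to $t$ is \emph{settled} if $P(s,t)$ is known, and it is \emph{open} otherwise. A \emph{candidate} is a walk $aP$, where $a$ is a known essential arc and $P$ is a known non-trivial canonical path. At most $nm^*$ candidates ever arise.

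\begin{lemma}\label{lem:next}
If not all canonical paths are known, the next one is the least among the open arcs and the open candidates. Every open candidate is a path.
\end{lemma}
\begin{proof}
The next canonical path is the least of all open walks. Its proper subpaths are canonical, and by (O2) they are known. So it is an arc or a candidate. If a candidate $aP$ from $s$ to $t$ repeats a node, then $s$ lies on $P$. In that case $P(s,t)$ is a subpath of $P$, and it is known.
\end{proof}

It remains to find this minimum with few comparisons. Here we rely on a principle which goes back to Fredman \cite{Fredman}: if only few outcomes are possible, test the most popular one first.

\begin{proposition}\label{prop:sweep}
Given a presorting as in Proposition~\ref{prop:presort}, all canonical paths can be found with $O(n^2+nm^*)$ path comparisons.
\end{proposition}
\begin{proof}
We keep an index $j$, which initially is $0$, such that all canonical paths smaller than $q_j$ are known. Then all arcs in the buckets before the $j$th are settled. We watch three sets of paths:
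\begin{enumerate}[label=(\Alph*)]
\item the open deferred arcs with a deadline among $q_1,\dots,q_j$,
\item the open candidates, and
\item the open arcs in the $j$th bucket.
\end{enumerate}
All other open arcs are at least $q_{j+1}$. Let $R$ be the least path in these three sets. If $R$ exists and $R\prec q_{j+1}$, then $R$ is the next canonical path by Lemma~\ref{lem:next}, and it becomes known. Otherwise all canonical paths smaller than $q_{j+1}$ are known. In this case we increase $j$, or we stop if $j=p$. There are $O(n^2)$ such steps. Each takes $O(1)$ comparisons, provided that the minimum of each of the three sets is available. We explain how to maintain these minima.

An arc enters the set (A) only if it is still open when $j$ reaches its deadline, and then it is late. We insert it into a sorted list by binary search. This takes $O(n^2)$ comparisons in total.

For the other two sets we say that a type in $\cT$ \emph{survives} if its ordered list of canonical paths starts with the known ones, and if it agrees with the order established so far among the candidates. The true type always survives, and the set of survivors never grows. So the number of survivors can be halved at most $\log|\cT|$ times in succession.

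Each candidate which is open when it arises is inserted into a second sorted list, and this provides the minimum of (B). Every surviving type predicts the position of the new candidate. We test a position predicted by the largest number of survivors, using at most two comparisons. If it is wrong we find the right position by binary search. That position was predicted by at most half of the survivors. Hence the set (B) costs $O(nm^*+\log|\cT|\log n)$ comparisons.

For the set (C) we make a \emph{forecast} whenever we enter a bucket. Each surviving type predicts the order in which the open arcs of this bucket will be settled. Let $e_1$ be an arc which comes first for the largest number of survivors. Among these types, let $e_2$ be an arc which most often comes second, and so on. This defines an ordering $e_1,\dots,e_h$ of the set (C). With fewer than $h$ comparisons we compute the minimum of $\{e_i,\dots,e_h\}$ for every $i$. As long as the arcs are settled in the forecast order, the minimum of (C) is thus known.

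Now suppose that after $e_1,\dots,e_{i-1}$ an arc of (C) other than $e_i$ is settled. By the choice of $e_i$, at most half of the types which survived at the time of the forecast predicted this. We then make a new forecast for the remaining open arcs of the bucket. Only one forecast is in use at a time, so at most $\log|\cT|$ forecasts go wrong. Hence the set (C) costs $O(m+\sqrt n\log|\cT|)$ comparisons. Lemma~\ref{lem:types} completes the proof.
\end{proof}

\begin{theorem}\label{thm:comparisons}
All shortest paths in a digraph with non-negative weights can be found deterministically with $O(n^2+nm^*)$ path comparisons. The number $m^*$ need not be known in advance.
\end{theorem}
\begin{proof}
We run the procedures from Propositions~\ref{prop:presort} and~\ref{prop:sweep}. Types and scenarios only serve to select comparisons, while each conclusion is drawn from the comparisons made. So the result is correct whenever the procedures finish, even if $m^*>\kappa$. We abort if no scenario or no type is left, or once $n^2\log n$ comparisons have been spent. In that case we apply Theorem~\ref{thm:time}, and the total number of comparisons is $O(n^2\log n+nm^*)$.

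If $m^*>\kappa$, then $n^2\log n\le nm^*$, and the claim holds whether we abort or not. If $m^*\le\kappa$, then the true scenario and the true type are never lost, and the two procedures need only $O(n^2+nm^*)$ comparisons. So an abort can occur only if $n^2\log n=O(n^2+nm^*)$, and again the claim holds.
\end{proof}

\begin{corollary}
No family of weighted digraphs with $m^*=O(n)$ requires $\omega(n^2)$ path comparisons.
\end{corollary}

Since $m^*\le m$, the lower bound of \cite{KKP} shows that Theorem~\ref{thm:comparisons} is optimal, up to a constant factor, for the class of instances with $m^*\le\mu$, for any given $\mu$ with $n\le\mu\le n^2$.

\section{Concluding remarks}
\noindent
The procedures of Section~\ref{sec:dense} keep track of exponentially many types. Hence Theorem~\ref{thm:comparisons} does not give an efficient algorithm. It does show that a negative answer to the main question of \cite{Ess} cannot be obtained by counting comparisons. In view of Theorem~\ref{thm:time}, the following case is what remains of that question.

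\begin{problem}
Is there a path-comparison based algorithm with running time $O(n^2+nm^*)$ for digraphs with more than $n^2/\log n$ arcs and fewer than $n\log n$ essential arcs?
\end{problem}

Lemma~\ref{lem:inherit} requires that the neighbors of a source are sources as well. So our algorithm does not become faster if only some rows of the distance matrix are wanted.

\begin{problem}
For which $k<n$ can the shortest paths from $k$ given sources be found in time $O(k(n+m))$ by a path-comparison based algorithm?
\end{problem}

\end{document}
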